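\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Nm}{\operatorname{N}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Irrational quadratic forms in four prime variables}
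\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $F=\lambda_1x_1^2+\dots+\lambda_4x_4^2$, where $\lambda_1/\lambda_2$ and $\lambda_3/\lambda_4$ are positive rationals and $\lambda_1/\lambda_3$ is irrational. If $F$ is indefinite, we show that its values at prime arguments are dense in $\BR$. If $F$ is positive definite and $\lambda_1/\lambda_3$ is not a Liouville number, we show that the gaps between these values tend to zero. The classical method requires five variables. Our proof combines an average over conjugate prime factors in quadratic fields, the quadratic uniformity of the primes, and the half-dimensional sieve.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $F(\boldsymbol x)=\lambda_1x_1^2+\dots+\lambda_sx_s^2$ have non-zero real coefficients, not all in rational ratio. If $F$ is indefinite and $s\ge3$, then $F(\BZ^s)$ is dense in $\BR$, by Margulis's solution \cite{Margulis} of the Oppenheim conjecture. One expects the same when the variables are restricted to primes, and the Davenport--Heilbronn method proves this for $s\ge5$.

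The case $s=4$ is a long-standing problem. Even square-root cancellation in all four exponential sums would give a minor arc bound that exceeds the main term by a power of the logarithm. In this article we settle the problem for the forms with
\begin{equation}\label{eq:class}
\lambda_1/\lambda_2\in\BQ_{>0},\qquad \lambda_3/\lambda_4\in\BQ_{>0},\qquad \lambda_1/\lambda_3\notin\BQ .
\end{equation}

\subsection*{Principal results}
In the next two statements $s=4$, and $c>0$ is an absolute constant.

\begin{theorem}\label{thm:indef}
Assume \eqref{eq:class} and that $F$ is indefinite. Then for every $\beta\in\BR$ there are infinitely many quadruples of primes such that
$$|F(p_1,p_2,p_3,p_4)-\beta|<\exp\left(-(\log\max_ip_i)^{c}\right).$$
\end{theorem}

\begin{theorem}\label{thm:def}
Assume \eqref{eq:class}, that $F$ is positive definite, and that $\lambda_1/\lambda_3$ is not a Liouville number. Then for every sufficiently large real $\beta$ there are primes such that
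$$|F(p_1,p_2,p_3,p_4)-\beta|<\exp\left(-(\log\beta)^{c}\right).$$
\end{theorem}

For instance, the gaps between the numbers $p_1^2+p_2^2+\sqrt2\,(p_3^2+p_4^2)$ tend to zero. Both theorems follow from a statement at a single scale.

\begin{theorem}\label{thm:main}
There is an absolute constant $\kappa>0$ with the following property. Fix forms $Q_i=a_ix^2+b_iy^2$ $(i=1,2)$ with positive integer coefficients, a real number $\alpha\ne0$, and $0<\eta<\frac14$. Let $X$ be sufficiently large and satisfy
\begin{equation}\label{eq:dioph}
\|q\alpha\|\ge X^{-1+\eta}\qquad(1\le q\le X^{\eta}).
\end{equation}
Let $|\beta|\le X$, with $\beta=X$ if $\alpha>0$. Then the inequality
$$|Q_1(p_1,p_2)+\alpha Q_2(p_3,p_4)-\beta|<\exp\left(-(\log X)^\kappa\right)$$
has at least $X^{1-o(1)}$ solutions in primes $p_i\ll X^{1/2}$.
\end{theorem}

\subsection*{Brief history}
Davenport and Heilbronn \cite{DH} treated five integer variables. Prime variables were studied by Schwarz \cite{Schwarz} and Vaughan \cite{Vaughan74}, among others. With five prime squares one can approximate to within a negative power of $\max p_i$. With fewer, the known results allow an exceptional set of targets or coefficients; see Harman \cite{Harman}. As far as we know, density at prime arguments had not been established for any diagonal quaternary form with algebraic coefficients. The question of gaps for definite forms goes back to Davenport and Lewis \cite{DL}. For integer variables it was answered by Bentkus and G\"otze \cite{BG} when $s\ge9$ and by G\"otze \cite{Gotze} when $s\ge5$.

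On the rational side, Greaves \cite{Greaves} represented integers by two squares and two prime squares. Green and Sawhney \cite{GS} used factorisation in a quadratic field and Gowers norms to count primes of the form $p^2+nq^2$. The equation $p_1^2+\dots+p_4^2=N$ is the subject of the very recent preprint \cite{Four}, which also refers to \cite{GS,MTW}. We do not use \cite{Four}, and we claim no priority for the device of \S\ref{se:primes} in the rational setting.

\subsection*{Methods and further comments}
Let $D$ be a product of $k$ norms of split prime elements of a quadratic field. Conjugating some of the factors gives $2^k$ elements $\gamma$ of norm $D$, and the vectors $\gamma\bu$ all have the same norm. We apply Cauchy's inequality to this family. The diagonal then saves a factor $2^{k}$, which can exceed any power of $\log X$. Gaining from independent choices at the different primes is the idea behind Hooley's work \cite{Hooley} on roots of congruences; see also \cite{EH}. The off-diagonal terms involve four linear forms. As in \cite{FH,GS}, they are controlled by a Gowers norm, and Leng's theorem \cite{Leng1,Leng2} applies.

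The inequality confines the values of each binary form to a Bohr set whose density is much smaller than $2^{-k}$. So in \S\ref{se:primes} we bound the exceptional set relative to that Bohr set. It remains to solve an irrational inequality in integers, with growing coefficients. This we do in \S\ref{se:integers} by the half-dimensional sieve, with the switching argument of Iwaniec \cite{Iw72}.

Both rational ratios in \eqref{eq:class} are used in an essential way, and we prove nothing for general quaternary forms. The results are ineffective, since they rely on Siegel's theorem.

\subsection*{Notation and conventions}
Until the last subsection we work under the hypotheses of Theorem \ref{thm:main}. Implied constants may depend on $Q_1,Q_2,\alpha,\eta$, and on the parameter $A$ where it occurs. We write $\e(t)=\exp(2\pi it)$, and $\tau$ for the divisor function. With $c_0$ as in Theorem \ref{thm:leng}, put
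$$\kappa=c_0/5,\qquad \CL=\log X,\qquad \epsilon=\exp(-\CL^{\kappa}),\qquad W=30\prod_{i=1,2}a_ib_i(a_i+b_i).$$
A vector in $\BZ^2$ is \emph{admissible} if it is primitive and congruent to $(1,1)$ modulo $W$. We fix $c_1>0$ and $C\ge1$ such that, for all real $x,y\in(c_1X^{1/2},2c_1X^{1/2}]$,
\begin{equation}\label{eq:box}
Q_2(x,y)\le CX,\qquad X/2\le\beta-\alpha Q_2(x,y)\le CX-1 .
\end{equation}
It suffices to take $c_1$ small when $\alpha>0$ and large when $\alpha<0$.

\section{Recap on Gowers uniformity and sieves}

\subsection{Quadratic uniformity of the primes}
Let $\Lambda'(n)=\log|n|$ if $|n|$ is prime, and $\Lambda'(n)=0$ otherwise. Put
$$\Lambda_z(n)=\prod_{p<z}\frac{p}{p-1}1_{p\nmid n}.$$
Given a large $N$, let $z_1=\exp((\log N)^{1/10})$. For a small absolute $c'>0$, at most one real primitive character $\chi$ of conductor $q_1\le z_1$ has a real zero $\beta_1>1-c'/\log z_1$. If it exists, then $q_1\gg_B(\log N)^B$ for every $B$, by Siegel's theorem. Following \cite{TT}, put
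$$\Lambda^\sharp(n)=\Lambda_{z_1}(n)\left(1-|n|^{\beta_1-1}\chi(|n|)\right),\qquad\Lambda^\sharp(0)=0.$$
If there is no such character, we set $q_1=1$ and omit all terms involving $\chi$.

\begin{theorem}[Leng \cite{Leng1,Leng2}; see also \cite{MTW}]\label{thm:leng}
There is an absolute $c_0\in(0,\frac1{10})$ such that
$\|\Lambda-\Lambda^\sharp\|_{U^3[N]}\ll\exp(-(\log N)^{c_0})$.
\end{theorem}

There are $O(N^{1/2})$ proper prime powers up to $N$, so the same bound holds with $\Lambda'$ in place of $\Lambda$.

\begin{lemma}\label{le:vN}
Let $L_1,\dots,L_4$ be integral binary linear forms whose pairwise determinants are non-zero and at most $N$ in absolute value. Let $\CU\subset[-N,N]^2$ be a product of two arithmetic progressions on which $|L_i|\le N$. If $|f_2|,|f_3|,|f_4|\le1$, then
$$\sum_{\bu\in\CU}(\Lambda'-\Lambda^\sharp)(L_1(\bu))\prod_{i=2}^4f_i(L_i(\bu))\ll N^2(\log N)^2\exp(-(\log N)^{c_0}).$$
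\end{lemma}
\begin{proof}
Embed $[-N,N]$ in $\BZ/P\BZ$, for a prime $P\in(10N,20N)$. The Fourier coefficients of $1_\CU$ have $\ell^1$-norm $O((\log N)^2)$. Each additive character of $\bu$ can be absorbed into $f_3(L_3)f_4(L_4)$. The forms are pairwise independent modulo $P$, so their Cauchy--Schwarz complexity is at most $2$. The generalised von Neumann inequality \cite{GW} bounds the resulting average by the $U^3$-norm of the first function. Now apply Theorem \ref{thm:leng} to positive and negative arguments separately.
\end{proof}

\subsection{Sieve estimates}
Consider a finite measure $\mu$ and events $E_p$, indexed by a set of primes $p<z$. For square-free $d$ composed of these primes, write $\mu(\bigcap_{p\mid d}E_p)=Mg(d)+r_d$ with $g$ multiplicative. Let $S$ be the measure of the set where no $E_p$ occurs, and let $V=\prod_p(1-g(p))$.

If $0\le g(p)\le\min(\frac34,\frac5p)$, the fundamental lemma \cite[Chapter 6]{FI} gives, for $s\ge2$,
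\begin{equation}\label{eq:FL}
S=MV\left(1+O(\exp(-s))\right)+O\Big(\sum_{d\le z^s}|r_d|\Big),
\end{equation}
with absolute constants.

Suppose instead that $g(p)=1/p$, and that the sifting primes are, with finitely many exceptions, those inert in a fixed quadratic field. The half-dimensional sieve (\cite{Iw76}, \cite[Theorem 11.13 and Chapter 14]{FI}) gives, for $1\le s\le2$,
\begin{equation}\label{eq:half}
S\ge MV\left(f(s)-O((\log z)^{-1/6})\right)-\sum_{d\le z^s}|r_d|,\qquad f(s)\gg\sqrt{s-1}.
\end{equation}

We also need Landreau's inequality \cite{Landreau}. Put $\nu=\eta/100$. There is $C_0=C_0(\eta)$ such that
\begin{equation}\label{eq:Lan}
\tau(n)^3\ll\sum_{e\mid n,\ e\le X^\nu}\tau(e)^{C_0}\qquad(1\le n\le X).
\end{equation}

\subsection{Consequences of the Diophantine condition}
Call a real number $\theta$ \emph{minor} if $\|q\theta\|\ge X^{-1+\eta/2}$ for all $1\le q\le X^{\eta/2}$.

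\begin{lemma}\label{le:minor}
\begin{enumerate}
\item If $m,m'$ are non-zero integers with $|m|,|m'|\le X^{\eta/5}$, then $m\alpha/m'$ and $m/(m'\alpha)$ are minor.
\item Let $\theta$ be minor and let $j$ be an integer with $1\le|j|\le X^{\eta/10}$. Every quadratic Weyl sum of length $O(X^{1/2})$ with leading coefficient $j\theta$ is $O(X^{1/2-\eta/6})$. Moreover,
$$\sum_{\ell\le X^{2/3}}\min\left(X/\ell,\|\ell\theta\|^{-1}\right)\ll X^{1-\eta/3}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that one of the numbers $\theta$ in (1) satisfies $|q\theta-l|<X^{-1+\eta/2}$ with $q\le X^{\eta/2}$. Then $l\neq 0$. Clearing denominators gives $1\le q'\ll X^{7\eta/10}$ with $\|q'\alpha\|\ll X^{-1+7\eta/10}$, contrary to \eqref{eq:dioph}.

For (2), Dirichlet's theorem gives a reduced fraction with $|j\theta-l/q|\le q^{-2}$ and $X^{2\eta/5}\le q\le X^{1-\eta/2}$. Apply \cite[Lemmas 2.2 and 2.4]{Vaughan}.
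\end{proof}

For $0<\delta\le\frac14$, a multiple of a Fej\'er kernel gives a non-negative trigonometric polynomial
\begin{equation}\label{eq:fejer}
\omega(t)=\sum_{|h|\le1/\delta}\widehat\omega(h)\e(ht),\qquad 0\le\widehat\omega(h)\ll\delta,\qquad \omega(t)\ge1\ \text{ if }\|t\|\le\delta .
\end{equation}

\section{Prime points on binary forms}\label{se:primes}
In this section $Q=ax^2+by^2$ is either of $Q_1,Q_2$. We prove the following bound for an exceptional set.

\begin{theorem}\label{thm:binary}
Fix $A\ge1$. For large $X$ there is an integer $D$, with
\begin{equation}\label{eq:Dsize}
\epsilon^{-1}\le D\le\exp(\CL^{2\kappa}),
\end{equation}
that has the following property. Call an admissible $\bu$ \emph{deficient} if $DQ(\bu)$ is not of the form $Q(p,p')$ with $p,p'$ prime. Then, uniformly for minor $\theta$, real $\xi$ and $\exp(-2\CL^{2\kappa})\le\delta\le\frac14$,
$$\#\{\bu\text{ deficient}:DQ(\bu)\le CX,\ \|\theta Q(\bu)+\xi\|\le\delta\}\ll\frac{\delta X}{D\CL^{A}}.$$
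\end{theorem}

Let $K=\BQ(\sqrt{-ab})$ and $\CO=\BZ[\sqrt{-ab}]$, so that $W\CO_K\subset\CO$. We identify $\bu=(x,y)$ with $ax+y\sqrt{-ab}$. Then $\gamma=g+h\sqrt{-ab}\in\CO$ acts by
\begin{equation}\label{eq:action}
\gamma\bu=(gx-bhy,\ ahx+gy),\qquad Q(\gamma\bu)=\Nm(\gamma)Q(\bu).
\end{equation}

Take $N=\lceil((a+b)CX)^{1/2}\rceil$; this determines $z_1$, $\chi$ and $q_1$. Put
$$Y=\epsilon^{-1},\qquad k=\lceil(\log\CL)^2\rceil,\qquad w=\CL^{9A+60}.$$
Fix an absolute $s_0\ge2$ for which the relative error in \eqref{eq:FL} is at most $\frac12$.

If $\chi$ exists, the part of $q_1$ coprime to $W$ is square-free and exceeds $w$. We may therefore fix a square-free $r\mid q_1$ with $(r,W)=1$ and $r\ge w$, such that either $r$ is prime or $r\le w^2$.

\subsection{Choice of the multipliers}
For square-free $m$ coprime to $W$, let $T(m)$ be the group of elements of norm $1$ in $(\CO/m\CO)^\times$. For $\gamma,\gamma'$ of the same norm $D$, write
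$$\gamma\overline{\gamma'}=G+H\sqrt{-ab},\qquad \Delta(\gamma,\gamma')=DGH.$$

\begin{lemma}\label{le:choice}
There are $\pi_1,\dots,\pi_k\in1+W\CO$, whose norms are distinct primes in $(Y,2Y]$, with the following properties. Let $\gamma_0=\pi_1\cdots\pi_k$, and let $\Gamma$ be the set of the $2^k$ products obtained by conjugating some of the factors.
\begin{enumerate}
\item Let $m\le w^{s_0}$ be square-free and coprime to $W$, and let $S\subset T(m)$. The proportion of $\gamma\in\Gamma$ with $\gamma/\gamma_0\bmod m\in S$ differs from $\#S/\#T(m)$ by at most $w^{-2s_0}$.
\item If $\chi$ exists, then $4^{-k}\sum_{\gamma\ne\gamma'}(r,\Delta(\gamma,\gamma'))/r\le w^{-1/3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\CP$ be the set of $\pi\in1+W^2\CO_K$ whose norm is a prime in $(Y,2Y]$ not dividing $q_1$. No unit other than $1$ lies in $1+W^2\CO_K$, and $w^{s_0}$ is a fixed power of $\log Y$. The Siegel--Walfisz theorem for ray classes \cite{Goldstein} therefore shows that $\#\CP\asymp Y/\log Y$. It also shows that each class of $(\CO/m\CO)^\times$ receives its expected share of $\CP$, up to a factor $1+o(1)$, uniformly for $m$ as in (1). Choose $\pi_1,\dots,\pi_k$ independently and uniformly from $\CP$. Their norms are distinct with probability $1-o(1)$.

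Let $\psi$ be a non-trivial character of $T(m)$. The map $x\mapsto\overline x/x$ takes $(\CO/m\CO)^\times$ onto $T(m)$, so $\psi(\overline\pi/\pi)$ has mean $o(1)$. Hence
$$2^{-k}\sum_{\gamma\in\Gamma}\psi(\gamma/\gamma_0)=\prod_{j\le k}\frac{1+\psi(\overline{\pi_j}/\pi_j)}2$$
has mean square at most $(2/3)^k$. There are $\CL^{O(1)}$ pairs $(m,\psi)$. With probability $1-o(1)$, all these averages are therefore at most $(9/10)^k$ in modulus. This is smaller than any fixed power of $1/\CL$, and (1) follows by orthogonality.

For (2), fix two different patterns of conjugation and an index $j$ at which they differ. Condition on the $\pi_i$ with $i\ne j$. Up to conjugation, $\gamma\overline{\gamma'}=\pi_j^2\zeta$, where $\zeta$ is fixed and coprime to $r$. Thus
$$GH=\pm\frac{\pi_j^4\zeta^2-\overline{\pi_j}^4\overline\zeta^2}{4\sqrt{-ab}}$$
is a binary quartic form in the coordinates of $\pi_j$, and it is non-zero modulo each $p\mid r$. It has at most $4p$ zeros modulo $p$.

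For $e\mid r$ with $e\le Y^{1/2}$, the probability that $e\mid GH$ is thus $O(\tau(e)^2e^{-1}\log Y)$. If $e>Y^{1/2}$, then $e=r$ is prime, and the probability is $O(Y^{-1/2}\log Y)$. Since $(r,D)=1$, the expectation of $(r,\Delta)/r$ is
$$\ll\left(\tau(r)^3/r+Y^{-1/2}\right)\log Y=o(w^{-1/3}).$$
By Markov's inequality, (2) holds with probability $1-o(1)$.
\end{proof}

We fix such a choice and put $D=\Nm(\gamma_0)$. Then \eqref{eq:Dsize} holds. No $\gamma\in\Gamma$ is divisible by a rational prime, and $\gamma\bu\equiv\bu\bmod W$. If $\gamma\ne\gamma'$, the ideal $(\gamma\overline{\gamma'})$ differs from its conjugate, so $0<|\Delta(\gamma,\gamma')|\le D^3$.

\subsection{The local model}
Put
$$\Phi(x,y)=\Lambda'(x)\Lambda'(y),\qquad\Phi_0(x,y)=\Lambda_w(x)\Lambda_w(y).$$

\begin{lemma}\label{le:local}
Every admissible $\bu$ satisfies $2^{-k}\sum_{\gamma\in\Gamma}\Phi_0(\gamma\bu)\gg(\log w)^{-2}$.
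\end{lemma}
\begin{proof}
The coordinates of $\gamma\bu$ are coprime to $W$. Let $p<w$ with $p\nmid W$, so that $p\ge7$. The vector $\bv=\gamma_0\bu$ is non-zero modulo $p$. Let $g(p)$ be the proportion of $t\in T(p)$ for which $t\bv$ has a zero coordinate.

If $p\mid Q(\bv)$, then $t\bv$ is a non-zero isotropic vector, and $g(p)=0$. Otherwise $t\mapsto t\bv$ injects $T(p)$ into the conic $Q\equiv Q(\bv)$, which meets the axes in at most four points. In both cases $g(p)\le4/(p-1)$. By Lemma \ref{le:choice}(1) and \eqref{eq:FL}, a proportion $\gg(\log w)^{-4}$ of the $\gamma$ have $\Phi_0(\gamma\bu)\ne0$. Each non-zero value is $\asymp(\log w)^2$.
\end{proof}

\subsection{The correlations}
Let $U=(CX/D)^{1/2}$, and let $\CU$ be the set of $\bu\in[-U,U]^2$ with $\bu\equiv(1,1)\bmod W$. With $\omega$ as in \eqref{eq:fejer}, put $\mu(\bu)=\omega(\theta Q(\bu)+\xi)$.

For a convex set $\CK\subset[-U,U]^2$, a modulus $m\le\exp(\CL^{2/3})$ and any $\bv$, we have
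\begin{equation}\label{eq:equi}
\sum_{\bu\in\CK,\ \bu\equiv\bv\bmod m}\mu(\bu)=\widehat\omega(0)\frac{\operatorname{area}(\CK)}{m^2}+O(X^{1-\eta/6}).
\end{equation}
Indeed, the frequency $h=0$ gives the main term, with error $O(U)$. For $h\ne0$ we fix $y$ and apply Lemma \ref{le:minor}(2) to the sum over $x$, with $j=ham^2$.

\begin{lemma}\label{le:corr}
For distinct $\gamma,\gamma'\in\Gamma$ and $\Delta=\Delta(\gamma,\gamma')$, we have
$$\sum_{\bu\in\CU}\mu(\bu)(\Phi-\Phi_0)(\gamma\bu)\,(\Phi-\Phi_0)(\gamma'\bu)\ll\delta U^2\CL^5\left(\frac1w+\left(\frac{(r,\Delta)}r\right)^{1/3}\right).$$
The last term is absent if $\chi$ does not exist.
\end{lemma}
\begin{proof}
Write $\gamma\bu=(L_1,L_2)$ and $\gamma'\bu=(L_3,L_4)$. By \eqref{eq:action}, the pairwise determinants of these forms are, up to sign, $D$, $G$, $aH$ and $bH$. Each $L_i$ is non-zero modulo every $p\nmid W$, and $|L_i|\le N$ on $\CU$. The summand expands into four products $\mu(\bu)\prod_if_i(L_i)$ with $f_i\in\{\Lambda',\Lambda_w\}$, two with each sign.

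\textbf{Step I.} We replace each $\Lambda'$ by $\Lambda^\sharp$, one factor at a time. Expand $\omega$, noting that $\sum_h\widehat\omega(h)\ll1$. Since
$$DQ(\bu)=aL_1^2+bL_2^2=aL_3^2+bL_4^2,$$
the phase $\e(h\theta Q(\bu))$ can be absorbed into the pair of functions that does not contain the factor being replaced. By Lemma \ref{le:vN}, the total error is $O(X\exp(-\CL^{4\kappa}))$. This is acceptable, because $\delta U^2\ge X\exp(-3\CL^{2\kappa})$.

\textbf{Step II.} We expand each $\Lambda^\sharp$, separate the signs of the $L_i$, and write
$$|n|^{\beta_1-1}=\int_0^11_{|n|\le t^{-1/(1-\beta_1)}}\,dt .$$
We obtain $O(1)$ averages of sums of the shape $\pm\sum_{\bu\in\CK}\mu(\bu)\Psi(\bu)$, where $\CK$ is convex and
$$\Psi(\bu)=1_{\bu\equiv(1,1)\bmod W}\prod_{i=1}^4\Lambda_{y_i}(L_i(\bu))\prod_{i\in I}\chi(L_i(\bu)),\qquad y_i\in\{w,z_1\}.$$
In the four terms with $I=\emptyset$ no subdivision is needed, and $\CK=[-U,U]^2$.

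Fix $\bu$ modulo $Wq_1$, and sieve by the remaining primes, each of which removes a proportion at most $4/p$. We use \eqref{eq:FL} with $s=\CL^{1/2}$ and bound the remainders by \eqref{eq:equi}. Summing over the classes gives
\begin{equation}\label{eq:eval}
\sum_{\bu\in\CK}\mu(\bu)\Psi(\bu)=\widehat\omega(0)\operatorname{area}(\CK)\,\mathfrak S+O\left(X\exp(-\CL^{1/3})\right),
\end{equation}
where $\mathfrak S$ is the mean value of the periodic function $\Psi$. The error is again acceptable. By the Chinese remainder theorem, $\mathfrak S=\prod_p\sigma_p$. Here $|\sigma_p|\le(1-1/p)^{-4}$ for $p<z_1$, and $|\sigma_p|\le1$ otherwise.

\textbf{Step III.} Suppose that $I=\emptyset$. The factors $\sigma_p$ with $p<w$ are the same in all four terms. For $p\ge w$ we have $\sigma_p=1+O(1/p)$. If also $p\nmid\Delta$, then the forms are pairwise independent modulo $p$, and $\sigma_p=1+O(1/p^2)$. Thus $\prod_{p\ge w}\sigma_p=1+O(\CL/w)$. The four signed main terms therefore add up to $O(\delta U^2\CL^5/w)$.

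Suppose that $I\ne\emptyset$, and let $p\mid r$ with $p\nmid\Delta$. The $p$-component of $\chi$ is the Legendre symbol, and $\prod_{i\in I}L_i$ is square-free modulo $p$. Weil's bound gives $\sigma_p\ll p^{-1/2}$; the coprimality conditions affect only $O(p)$ of the $p^2$ classes. Hence $\mathfrak S\ll\CL^4((r,\Delta)/r)^{1/3}$, and the lemma follows from \eqref{eq:eval}.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm:binary}]
We bound the terms $\gamma=\gamma'$ trivially, using \eqref{eq:equi}. For the others we use Lemma \ref{le:corr}, H\"older's inequality and Lemma \ref{le:choice}(2). This gives
$$\sum_{\bu\in\CU}\mu(\bu)\Big|2^{-k}\sum_{\gamma\in\Gamma}(\Phi-\Phi_0)(\gamma\bu)\Big|^2\ll\delta U^2\CL^5\left(2^{-k}+w^{-1/9}\right)\ll\delta U^2\CL^{-A-1}.$$
Every vector counted in the theorem lies in $\CU$, has $\mu(\bu)\ge1$, and has $\Phi(\gamma\bu)=0$ for all $\gamma$. By Lemma \ref{le:local}, it contributes $\gg(\log w)^{-4}$ to the left side.
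\end{proof}

\section{The inequality in integers}\label{se:integers}
Our next goal is a lower bound that is uniform in the multipliers.

\begin{theorem}\label{thm:integers}
Let $D_1,D_2$ be integers satisfying \eqref{eq:Dsize}. The number of pairs of admissible vectors $\bu,\bv$ with
\begin{equation}\label{eq:pairs}
|D_1Q_1(\bu)+\alpha D_2Q_2(\bv)-\beta|<\epsilon,\qquad D_1Q_1(\bu),\,D_2Q_2(\bv)\le CX
\end{equation}
is $\gg\epsilon X/(D_1D_2\CL)$.
\end{theorem}

Write $K_i=\BQ(\sqrt{-a_ib_i})$. The words \emph{split} and \emph{inert} refer to $K_1$.

\subsection{Reduction to a sieve problem}
\begin{lemma}\label{le:genus}
There are fixed positive integers $E_0$ and $W'$, with $W'$ divisible by the discriminant of $K_1$, such that the following holds. If $n\equiv1\bmod W'$ is a product of split primes, then $E_0n=Q_1(\bu)$ for some admissible $\bu$.
\end{lemma}
\begin{proof}
Let $\mathfrak C$ be the ray class group of $K_1$ modulo $W^2$, and let $\mathfrak H=\{\mathfrak c/\overline{\mathfrak c}:\mathfrak c\in\mathfrak C\}$. The class field $L$ of $\mathfrak C/\mathfrak H$ is Galois over $\BQ$, and $\operatorname{Gal}(L/K_1)$ is central of index $2$. So $L$ is abelian over $\BQ$, and it lies in $\BQ(\e(1/W'))$ for some multiple $W'$ of $W$. By Artin reciprocity, every integral ideal of norm $\equiv1\bmod W'$ has its class in $\mathfrak H$.

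For each $\mathfrak c\in\mathfrak C$, choose prime ideals $\mathfrak p_{\mathfrak c}\in\mathfrak c$ and $\mathfrak q_{\mathfrak c}\in\mathfrak c^{-1}$, all lying above distinct split primes not dividing $W$. Their product $\mathfrak d$ has trivial class. Enlarge $W'$ to a multiple of $\Nm\mathfrak d$ and of the discriminant.

Given $n$, choose an ideal $\mathfrak n$ of norm $n$ that is divisible by no rational prime. Its class is $\mathfrak c/\overline{\mathfrak c}$ for some $\mathfrak c$. Then $\mathfrak n\mathfrak d\,\overline{\mathfrak p_{\mathfrak c}}/\mathfrak p_{\mathfrak c}$ has a generator $\zeta\in1+W^2\CO_{K_1}$, and no rational prime divides $\zeta$. Put $\bu=\zeta\cdot(1,1)$, with the action \eqref{eq:action}. Then $\bu\equiv(1,1)\bmod W$. It is primitive, since $a_1+\sqrt{-a_1b_1}$ is invertible modulo every $p\nmid W$. So we may take $E_0=(a_1+b_1)\Nm\mathfrak d$.
\end{proof}

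Let $\psi(t)=\exp(-1/(1-t^2))$ for $|t|<1$, and $\psi(t)=0$ otherwise. Its Fourier transform satisfies $\widehat\psi(t)\ll\exp(-|t|^{1/3})$. Put $E=E_0D_1$. Let $\CB$ be the set of admissible vectors with both coordinates in $(c_1(X/D_2)^{1/2},2c_1(X/D_2)^{1/2}]$. Define
$$\rho(n)=1_{n\equiv1\bmod W'}\sum_{\bv\in\CB}\psi\left(\frac{En+\alpha D_2Q_2(\bv)-\beta}{\epsilon}\right),\qquad \CX=\frac{\epsilon\widehat\psi(0)\#\CB}{EW'}\asymp\frac{\epsilon X}{D_1D_2}.$$
By \eqref{eq:box}, $\rho$ is supported on $1\le n\le CX/E\le X$. In a non-zero term, each of $n$ and $Q_2(\bv)$ determines the other. By Lemma \ref{le:genus}, it suffices to prove that
\begin{equation}\label{eq:goal}
\sum_{n\text{ has no inert prime factor}}\rho(n)\gg\CX/\CL.
\end{equation}

\subsection{The level of distribution}
Put $R=\exp(\CL^{1/2})$ and $Z=X^{1/2}R^{-100}$. Note that $E$, $D_2$ and $1/\epsilon$ are all $R^{o(1)}$.

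\begin{lemma}\label{le:level}
We have
$$\sum_{d\le Z,\ (d,W')=1}\Big|\sum_{d\mid n}\rho(n)-\frac{\CX}d\Big|\ll XR^{-1/5}.$$
\end{lemma}
\begin{proof}
We detect the primitivity of $\bv$ by summing the M\"obius function over $g\mid\bv$. The terms $g>R$ contribute $O(X/R)$ to $\CX$. By Cauchy's inequality, their contribution to $\sum_d|\sum_{d\mid n}\rho(n)|$ is
$$\ll\Big(\sum_{n\le X}\tau(n)^3\Big)^{1/2}\Big(\sum_{g>R}\tau(g)^2\frac X{g^2}\Big)^{1/2}\ll XR^{-1/5}.$$
Here we used that $n$ and $n'=Q_2(\bv)$ determine each other, and that $n'$ arises from $O(\tau(n'))$ vectors.

Fix $g\le R$. Both coordinates of $\bv$ now run over progressions of difference $gW$. Apply Poisson summation to $n$, which lies in one class modulo $W'd$. The zero frequency gives the main term. The frequencies $|h|>dR$ are negligible, by the decay of $\widehat\psi$. The rest contribute
$$\ll\frac1d\sum_{1\le h\le dR}\Big|\sum_{\bv}\e\left(\frac{h\alpha D_2Q_2(\bv)}{EW'd}\right)\Big|.$$
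The inner sum is a product of two Weyl sums of length at most $X^{1/2}$. We bound the product by the sum of the squares and apply Weyl differencing. It is then enough to prove that
\begin{equation}\label{eq:typeI}
\sum_{d\le Z}\frac1d\sum_{h\le dR}\Big(X^{1/2}+\sum_{j\le X^{1/2}}\min\left(X^{1/2},\|hj\theta/d\|^{-1}\right)\Big)\ll XR^{-4},
\end{equation}
where $\theta=2ag^2W^2\alpha D_2/(EW')$ with $a\in\{a_2,b_2\}$. This $\theta$ is minor, and $R^{-3}\le|\theta|\le R^3$.

The term $X^{1/2}$ contributes $O(XR^{-99})$. For the rest, we split dyadically into $Z'/2<d\le Z'$ and $\|hj\theta/d\|\le1/T$, where $1\le Z'\le Z$ and $1\le T\le X^{1/2}$. Put $\delta=Z'/T$ and $M=Z'RX^{1/2}$. It suffices to show that $\CN/\delta\ll XR^{-5}$, where $\CN$ counts the integer solutions of
$$|\theta hj-dl|\le\delta,\qquad 1\le d\le Z',\qquad h,j\ge1,\qquad hj\le M.$$
The solutions with $l=0$ number $O(Z'\delta R^3\CL)$, which is acceptable.

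The other solutions number $O(\sum\tau(m)\tau(|m'|))$, where the sum is over $1\le m\le M$ and $m'\ne0$ with $|\theta m-m'|\le\delta$. Each $m$ has $O(1+\delta)$ partners. Each $m'$ is $O(R^3M)$ and has $O((1+\delta)R^3)$ partners. Hence $\sum\tau(m)^2\tau(|m'|)^2\ll(1+\delta)MR^7$. Let $\varpi M$ be the number of $m\le M$ with $\|\theta m\|\le\delta$. By Cauchy's inequality, the contribution to $\CN/\delta$ is
$$\ll(1+\delta^{-1})MR^4\varpi^{1/2}\ll XR^{-95}+TX^{1/2}R^5\varpi^{1/2}.$$
This suffices if $T\le X^{1/2}R^{-10}$.

Otherwise $\delta\le R^{-90}$ and $\delta/M\le R^9/X$. We claim that $\varpi\ll R^{-30}$, which finishes the proof. Take the least $q\ge1$ with $\|q\theta\|\le1/M$, so that $q\le M$. If $q\ge R^{30}$, splitting into blocks of length $q$ gives
$$\varpi M\ll(M/q)(q\delta+1)\ll MR^{-30}.$$
If $q<R^{30}$, then $\|q\theta\|\ge X^{-1+\eta/2}$. In each class modulo $q$, the points $\theta m$ advance in steps of length $\|q\theta\|$ and go around the circle at most once. Thus $\varpi M\ll q(1+\delta X^{1-\eta/2})\ll MR^{-30}$.
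\end{proof}

\subsection{Integers with two large inert prime factors}
Put $\sigma=\CL^{-1/10}$ and $z=X^{1/2-\sigma}$. Let $\CM$ be the set of products $\ell=mp$, where $m\le X^{2\sigma}$ is a product of split primes and $p\in[z,X^{1/2}]$ is inert. Then $\ell\le X^{2/3}$, and Mertens' theorem in progressions gives
\begin{equation}\label{eq:mertens}
\sigma\ll\sum_{\ell\in\CM}\frac1\ell\ll\sigma(\sigma\CL)^{1/2}.
\end{equation}

\begin{lemma}\label{le:switch}
With $p'$ running over primes, we have
$$\sum_{\ell\in\CM}\sum_{p'\ge z}\rho(\ell p')\ll\CX\sigma^{3/2}\CL^{-1/2}(\log\CL)^{O(1)}.$$
\end{lemma}
\begin{proof}
For $j\ge1$ and $n'\in\BZ$, put
$$b(j,n')=\sum_{\ell\in\CM,\ \ell j\le CX/E}\psi\left(\frac{E\ell j+\alpha D_2n'-\beta}{\epsilon}\right).$$
This vanishes unless $|n'|\le X$. By counting ideals of $K_2$, the number of $\bv$ with $Q_2(\bv)=n'$ is $O(\phi(n'))$ for a non-negative multiplicative function $\phi\le\tau$. We may take $\phi(p)=1+\chi_{K_2}(p)$ for $p\nmid W$. So it suffices to bound
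$$\Sigma=\sum_{p'\ge z}\ \sum_{n'\ge1}b(p',n')\phi(n').$$

For $d,e\le X^{5\nu}$ we claim that
\begin{equation}\label{eq:bdist}
\sum_{d\mid j,\ e\mid n'}b(j,n')=\frac{\CY}{de}+O(X^{1-\eta/3}),\qquad \CY=\frac{\epsilon\widehat\psi(0)CX}{|\alpha|D_2E}\sum_{\ell\in\CM}\frac1\ell .
\end{equation}
Apply Poisson summation to $n'$. The zero frequency gives the main term, with error $O(X^{2/3})$. The other coefficients have total mass $O(1)$, and those with $|h|>eR$ are negligible. For $0<|h|\le eR$, the sum over $j$ is $O(\min(X/\ell,\|\ell\theta\|^{-1}))$, where $\theta=hEd/(\alpha D_2e)$. Both parts of Lemma \ref{le:minor} now give \eqref{eq:bdist}.

We conclude by the method of Erd\H os \cite{Erdos}. Put $y=X^{1/(\log\CL)^2}$ and write $n'=gt$, where $g$ is the part of $n'$ composed of primes below $y$.

If $g>X^\nu$, then $n'$ has a $y$-smooth divisor in $(X^\nu,yX^\nu]$. By Rankin's trick, the reciprocals of such divisors add up to $O(X^{-\nu/\log y}\CL^{O(1)})$. By \eqref{eq:bdist}, these pairs $(j,n')$ have total weight $O_B(\CY\CL^{-B})$ for every $B$. Also $\sum_{j,n'\ge1}b(j,n')\tau(n')^2\ll\CY\CL^{O(1)}$, by \eqref{eq:Lan} and \eqref{eq:bdist}. Cauchy's inequality shows that these pairs contribute $O(\CY/\CL)$ to $\Sigma$.

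If $g\le X^\nu$, we use $\phi(n')\ll\phi(g)\sum_{e\mid t,\,e\le X^\nu}\tau(e)^{C_0}$. For fixed $g$ and $e$, neither $j=p'$ nor $n'/(ge)$ has a prime factor below $y$. Apply \eqref{eq:FL} with $s=2$ and sifting density $2/p-1/p^2$, using \eqref{eq:bdist} for the remainders. The total weight of these pairs is $O(\CY/(ge(\log y)^2))$. Finally,
$$\sum_g\frac{\phi(g)}g\ll\log y,\qquad\sum_e\frac{\tau(e)^{C_0}}e\ll\left(\frac{\CL}{\log y}\right)^{O(1)},$$
since $g$ is $y$-smooth and $e$ has no prime factor below $y$. Thus $\Sigma\ll\CY\CL^{-1}(\log\CL)^{O(1)}$, and the lemma follows from \eqref{eq:mertens}.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm:integers}]
We sift $\rho$ by the inert primes $p<z$ not dividing $W'$. In \eqref{eq:half} we take $z^s=Z$, so that $s-1\asymp\sigma$ and $V\asymp\CL^{-1/2}$. By Lemma \ref{le:level}, the surviving integers have total weight $\gg\CX\sigma^{1/2}\CL^{-1/2}$.

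A survivor $n$ satisfies $\chi_{K_1}(n)=1$ and $n\le X<z^3$. Counted with multiplicity, it therefore has either no inert prime factor or exactly two. In the second case $n=\ell p'$ with $\ell\in\CM$ and $p'\ge z$. By Lemma \ref{le:switch}, such $n$ carry a proportion $O(\sigma(\log\CL)^{O(1)})=o(1)$ of the surviving weight. This proves \eqref{eq:goal}.
\end{proof}

\section{Proof of the main theorems}

\subsection{Completion of the proof of Theorem \ref{thm:main}}
Let $D_1,D_2$ satisfy \eqref{eq:Dsize}, and put $\CX_0=\epsilon X/(D_1D_2)$. If \eqref{eq:pairs} holds, then $n_1=Q_1(\bu)$ and $n_2=Q_2(\bv)$ determine each other. They lie in the Bohr sets
$$B_i=\{1\le n\le CX/D_i:\ \|\theta_in+\xi_i\|\le\delta_i\},$$
where
$$(\theta_1,\xi_1,\delta_1)=\left(\frac{D_1}{\alpha D_2},\frac{-\beta}{\alpha D_2},\frac{\epsilon}{|\alpha|D_2}\right),\qquad(\theta_2,\xi_2,\delta_2)=\left(\frac{\alpha D_2}{D_1},\frac{-\beta}{D_1},\frac{\epsilon}{D_1}\right).$$
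Both $\theta_i$ are minor, both $\delta_i$ lie in the range allowed in Theorem \ref{thm:binary}, and $\delta_iX/D_i\asymp\CX_0$.

For $e\le X^\nu$, the majorant \eqref{eq:fejer} and the bound for a geometric series show that $B_i$ contains $O(\CX_0/e+X^{1-\eta/2})$ multiples of $e$. By \eqref{eq:Lan},
\begin{equation}\label{eq:tau}
\sum_{n\in B_i}\tau(n)^3\ll\CX_0\CL^{C_1},
\end{equation}
where $C_1$ depends only on $\eta$.

Now take $A=C_1+3$, and let $D_i$ be the integer that Theorem \ref{thm:binary} provides for $Q_i$. There are $O(\CX_0\CL^{-A})$ deficient $\bu$ with $Q_1(\bu)\in B_1$. By Cauchy's inequality, the number of pairs \eqref{eq:pairs} with $\bu$ deficient is
$$\ll\left(\CX_0\CL^{-A}\right)^{1/2}\Big(\sum_{(n_1,n_2)}\tau(n_1)\tau(n_2)^2\Big)^{1/2}\ll\CX_0\CL^{-3/2}.$$
Here the sum is over the pairs of values that occur, and we used \eqref{eq:tau} with $\tau(n_1)\tau(n_2)^2\le\tau(n_1)^3+\tau(n_2)^3$. The same bound holds for the pairs with $\bv$ deficient.

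By Theorem \ref{thm:integers}, there remain $\gg\CX_0/\CL=X^{1-o(1)}$ pairs in which neither vector is deficient. By the divisor bound, they give $X^{1-o(1)}$ distinct pairs $(n_1,n_2)$. For each of these there are primes with $D_1n_1=Q_1(p_1,p_2)$ and $D_2n_2=Q_2(p_3,p_4)$, and \eqref{eq:pairs} is the required inequality.\qed

\subsection{Completion of the proofs of Theorems \ref{thm:indef} and \ref{thm:def}}
By \eqref{eq:class} we may write $F=\lambda(Q_1+\alpha Q_2)$, with $\lambda\neq0$ and $\alpha$ irrational. We take $c=\kappa/2$.

Suppose that $F$ is indefinite, so that $\alpha<0$. Let $q$ be the denominator of a convergent of $\alpha$. Then $\|m\alpha\|\ge1/(2q)$ for $1\le m<q$. So \eqref{eq:dioph} holds with $X=q^2$ and $\eta=\frac15$, once $q$ is large. Apply Theorem \ref{thm:main} with the target $\beta/\lambda$. Its solutions have $\max p_i\le X$ and $|F-\beta|<|\lambda|\epsilon\le\exp(-\CL^{c})$. Their number tends to infinity with $q$. This proves Theorem \ref{thm:indef}.

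Under the hypotheses of Theorem \ref{thm:def}, we have $\lambda,\alpha>0$ and $\|m\alpha\|\gg m^{-B}$ for some $B\ge1$. So \eqref{eq:dioph} holds for all large $X$, with $\eta=1/(B+4)$. Apply Theorem \ref{thm:main} with both $X$ and the target equal to $\beta/\lambda$.\qed

\begin{thebibliography}{99}
\bibitem{BG} V. Bentkus and F. G\"otze, Lattice point problems and distribution of values of quadratic forms. \emph{Ann. of Math.} \textbf{150} (1999), 977--1027.
\bibitem{DH} H. Davenport and H. Heilbronn, On indefinite quadratic forms in five variables. \emph{J. London Math. Soc.} \textbf{21} (1946), 185--193.
\bibitem{DL} H. Davenport and D. J. Lewis, Gaps between values of positive definite quadratic forms. \emph{Acta Arith.} \textbf{22} (1972), 87--105.
\bibitem{Erdos} P. Erd\H os, On the sum $\sum_{k=1}^x d(f(k))$. \emph{J. London Math. Soc.} \textbf{27} (1952), 7--15.
\bibitem{EH} P. Erd\H os and R. R. Hall, On the angular distribution of Gaussian integers with fixed norm. \emph{Discrete Math.} \textbf{200} (1999), 87--94.
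\bibitem{FH} N. Frantzikinakis and B. Host, Higher order Fourier analysis of multiplicative functions and applications. \emph{J. Amer. Math. Soc.} \textbf{30} (2017), 67--157.
\bibitem{FI} J. Friedlander and H. Iwaniec, \emph{Opera de Cribro}. Amer. Math. Soc. Colloquium Publications \textbf{57}, 2010.
\bibitem{Goldstein} L. J. Goldstein, A generalization of the Siegel--Walfisz theorem. \emph{Trans. Amer. Math. Soc.} \textbf{149} (1970), 417--429.
\bibitem{Gotze} F. G\"otze, Lattice point problems and values of quadratic forms. \emph{Invent. Math.} \textbf{157} (2004), 195--226.
\bibitem{GW} W. T. Gowers and J. Wolf, The true complexity of a system of linear equations. \emph{Proc. London Math. Soc.} \textbf{100} (2010), 155--176.
\bibitem{Greaves} G. Greaves, On the representation of a number in the form $x^2+y^2+p^2+q^2$ where $p,q$ are odd primes. \emph{Acta Arith.} \textbf{29} (1976), 257--274.
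\bibitem{GS} B. Green and M. Sawhney, Primes of the form $p^2+nq^2$. \emph{Acta Math.}, to appear; arXiv:2410.04189.
\bibitem{Harman} G. Harman, The values of ternary quadratic forms at prime arguments. \emph{Mathematika} \textbf{51} (2004), 83--96.
\bibitem{Hooley} C. Hooley, On the distribution of the roots of polynomial congruences. \emph{Mathematika} \textbf{11} (1964), 39--49.
\bibitem{Iw72} H. Iwaniec, Primes of the type $\varphi(x,y)+A$ where $\varphi$ is a quadratic form. \emph{Acta Arith.} \textbf{21} (1972), 203--234.
\bibitem{Iw76} H. Iwaniec, The half dimensional sieve. \emph{Acta Arith.} \textbf{29} (1976), 69--95.
\bibitem{Landreau} B. Landreau, A new proof of a theorem of van der Corput. \emph{Bull. London Math. Soc.} \textbf{21} (1989), 366--368.
\bibitem{Leng1} J. Leng, Improved quadratic Gowers uniformity for the von Mangoldt function. arXiv:2212.09635.
\bibitem{Leng2} J. Leng, Efficient equidistribution of nilsequences. arXiv:2312.10772.
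\bibitem{Margulis} G. A. Margulis, Formes quadratiques ind\'efinies et flots unipotents sur les espaces homog\`enes. \emph{C. R. Acad. Sci. Paris S\'er. I} \textbf{304} (1987), 249--253.
\bibitem{MTW} L. Matthiesen, J. Ter\"av\"ainen and M. Wang, Quantitative asymptotics for polynomial patterns in the primes. \emph{Mathematika} \textbf{72} (2026), e70103.
\bibitem{Schwarz} W. Schwarz, \"Uber die L\"osbarkeit gewisser Ungleichungen durch Primzahlen. \emph{J. Reine Angew. Math.} \textbf{212} (1963), 150--157.
\bibitem{Four} \emph{Sums of four squares of primes}. Preprint, arXiv:2612.18845 (2026).
\bibitem{TT} T. Tao and J. Ter\"av\"ainen, Quantitative bounds for Gowers uniformity of the M\"obius and von Mangoldt functions. arXiv:2107.02158.
\bibitem{Vaughan74} R. C. Vaughan, Diophantine approximation by prime numbers, II. \emph{Proc. London Math. Soc.} \textbf{28} (1974), 385--401.
\bibitem{Vaughan} R. C. Vaughan, \emph{The Hardy--Littlewood method}, second edition. Cambridge University Press, 1997.
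\end{thebibliography}
\end{document}
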